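\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cJ}{\mathcal{J}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\fL}{\mathfrak{L}}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\gr}{gr}
\title{The rational homology of instanton moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the rational homology of the moduli space of framed $SU(r)$
instantons on $S^4$, for every rank and charge and in every degree, as the
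cohomology of an explicit finite complex. For $SU(2)$ it is a Gelfand--Fuks
cohomology of vector fields on the line. This also gives the homology of the
$SU(2)$ caloron moduli spaces whose monopole charge exceeds their instanton
charge. The link is a germ of spectral curve built out of characteristic classes.
\end{abstract}

\section{Introduction}
The moduli spaces of self-dual gauge fields on $\mathbb R^4$ and its quotients
are unusually explicit. Instantons are given by the ADHM matrices \cite{ADHM},
or by framed holomorphic bundles on $\PP^1\times\PP^1$ \cite{At,Do}. Charbonneau
and Hurtubise \cite{CH1,CH2} used the Nahm transform to carry this description
over to $SU(2)$ calorons, where the bundle acquires a flag along a line. It has
nonetheless proved hard to read the topology off the matrices. In \cite{CH1},
even the connectedness of the space of calorons is left as a question.

Most of what is known concerns degrees that are small compared with the charge
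$k$. Atiyah and Jones \cite{AJ} conjectured that in such degrees the space $M_k$
of framed instantons has the homology of a triple loop space. This was proved for
$SU(2)$, up to degree about $k/2$, in \cite{BHMM}, and for the classical groups
in \cite{Ki,Ti}. Hurtubise and Murray \cite{HM} extended it to loop group flag
manifolds, which covers all groups and the spaces attached to calorons. For
$SU(2)$ monopoles, the homology is known in all degrees \cite{Se,CCMM}. For
instantons, outside the stable range, one has the case of charge two \cite{Ha},
some torsion classes \cite{BM}, and various alternating sums \cite{Fu,Yo,BFK}.
To our knowledge the individual Betti numbers have not been determined, even for
$SU(2)$.

Here we give a finite complex that computes all of them, for every $SU(r)$. For
$SU(2)$ it is as follows. Take even variables $q_m$ of degree $4m-4$ and odd
variables $c_m$ of degree $4m-1$, both of charge $m\ge1$, and set
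\begin{equation}\label{su2}
dq_m=\sum_{a+b=m}(2a+b)\,c_aq_b,\qquad dc_m=\sum_{a+b=m}b\,c_ac_b .
\end{equation}
Then \emph{$H_*(M_k;\Q)$ is the homology of the charge $k$ part of
$\Q[q]\otimes\Lambda[c]$.} This is the cohomology of the Lie algebra of vector
fields on the line vanishing to second order at a point, with coefficients in the
functions on quadratic differentials. It follows, for instance, that $M_k$ is
rationally acyclic up to degree $2k$, and that it has cohomology of Hodge weight
$4k$ exactly when $k$ is one of Euler's pentagonal numbers. We do not obtain a
closed formula for every Betti number, and we say nothing about torsion.

Virasoro and $W$-algebras are known to act on the equivariant cohomology of the
larger space of torsion free sheaves \cite{AGT,SV,MO}, and Hamiltonian vector
fields arise in the non-equivariant limit \cite{Da}. Our use of Hecke
modifications comes from that work and from \cite{Le}. The problem is to return
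from sheaves to bundles. We do so by allowing singularities only in a number of
disjoint strips. As long as there is at least one strip, the homology is even and
is a ring of functions on several spectral curves. The space $M_k$ is the case of
no strip, and a Mayer--Vietoris argument recovers it from the others, much as in
an Adams spectral sequence.

In Section \ref{sec:known}, we recall the moduli spaces and the facts about them
that we use. In Section \ref{sec:curves}, we define the complex. In Section
\ref{sec:strips}, we compute the homology of sheaves with singularities in strips.
In Section \ref{sec:remove}, we remove the singularities and arrive at the main
result, Theorem \ref{main}. In Section \ref{sec:betti}, we work out Betti numbers
for $SU(2)$ instantons and calorons.

\section{The work of Donaldson, Nakajima and Yoshioka}\label{sec:known}
Throughout, $r\ge2$, homology has rational coefficients, and $(z,w)$ are
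coordinates on $\C^2\subset\PP^1\times\PP^1$.

\subsection{Bundles and sheaves.}
By \cite{Do,At}, $M_k$ is the space of rank $r$ holomorphic bundles on
$\PP^1\times\PP^1$ with $c_2=k$, trivialised along the two lines at infinity. It
is open in the space $N_k$ of torsion free sheaves with the same framing. The
latter is smooth of dimension $2rk$ \cite{Na}. Its points are the isomorphism
classes of data $B_1,B_2\colon V\to V$, $I\colon\C^r\to V$, $J\colon V\to\C^r$
with $\dim V=k$ and $[B_1,B_2]+IJ=0$, such that the image of $I$ generates $V$.

The spaces $V$ form a bundle over $N_k$. We write $v_1,\dots,v_k$ for its Chern
roots, and $\tau_i=v_1^i+\dots+v_k^i$. Over $N_k\times\C^2$, the universal sheaf is
the cokernel of
\[
\alpha=(B_1-z,\,B_2-w,\,J)\colon V\to K,
\]
where the bundle $K$ is the kernel of the second map $V\oplus V\oplus\C^r\to V$ of
the ADHM monad. The \emph{singularities} of a sheaf are the points where it is not
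locally free. There are at most $k$ of them.

\begin{theorem}[{\cite[Sec.~3]{NY}} for a) and b); \cite{MN} for c)]\label{known}
a) There is a projective map $\pi\colon N_k\to U_k$ onto an affine variety, which
records $E^{\vee\vee}$ and the cycle of $E^{\vee\vee}/E$. The dilations of $\C^2$
contract $U_k$ to a vertex. The fibre over the vertex is the variety $Q^0_k$ of
length $k$ quotients of $\OO^r$ supported at the origin.

b) The inclusion $Q^0_k\subset N_k$ is a homology isomorphism, the homology of
$Q_k^0$ is spanned by algebraic cycles, and
\[
\sum_{k,n}\dim H_{2n}(N_k)\,T^ku^n=\prod_{m\ge1}\prod_{a=0}^{r-1}\frac1{1-T^mu^{rm+a-r}} .
\]

c) The classes $\tau_i$ generate $H^*(N_k)$.
\end{theorem}

\subsection{Patching.}
Call the eigenvalues of $B_1$ the \emph{jumping points} of $E$. They depend only on
$\pi(E)$. Over the complement of these points in the $z$-line, $E$ is canonically
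trivial, because the framing at $w=\infty$ extends along the fibres. Two sheaves
with disjoint jumping points can therefore be patched into one, which agrees with
each of them near its own jumping points. The spaces $V$ add.

For disjoint open sets $W,W'\subset\C$, patching identifies biholomorphically the
sheaves that jump only in $W\cup W'$ with pairs of sheaves that jump only in $W$
and only in $W'$. This is the factorisation property; see \cite{BFG}.

\subsection{Hecke modifications.}
Let $Z$ be the variety of pairs $E\subset E'$ with $E\in N_k$ and $E'\in N_{k-1}$,
and let $f\colon Z\to N_k$ and $g\colon Z\to N_{k-1}$ be the projections. It is
smooth of dimension $2rk-r+1$ \cite[Sec.~3]{SV}. If $L\subset V$ is the
tautological line bundle on $\PP(V)$, then $Z$ is the zero scheme of
$\alpha\colon L\to K$ in $\PP(V)\times\C^2$, the point of $\C^2$ being the support
of $E'/E$. The map $f$ is proper, and $g^*V=f^*V/L$. Put $\ell=c_1(L)$. The
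following computation is standard.

\begin{lemma}\label{hecke}
For $n\ge0$, one has $f_*\ell^n=(-1)^{r-1}(n+r)\,\tau_{n+r-1}$.
\end{lemma}

\begin{proof}
Work equivariantly for the torus of $\C^2$, with parameters
$\epsilon_1,\epsilon_2$ and $\epsilon=\epsilon_1+\epsilon_2$. The class of $Z$ is the
Euler class of $L^{-1}\otimes K$. Restricting it to the origin and integrating
over $\PP(V)$ shows that $-\epsilon_1\epsilon_2f_*\ell^n$ is the coefficient of
$\eta^{-1}$ in the expansion at infinity of
\[
\eta^n(\epsilon-\eta)^r\prod_{i=1}^k
\Bigl(1+\frac{\epsilon_1\epsilon_2}{(v_i-\eta)(v_i-\eta+\epsilon)}\Bigr).
\]
The equivariant cohomology of $N_k$ is free, since there is no odd cohomology. We
may thus divide by $\epsilon_1\epsilon_2$ and then set $\epsilon_1=\epsilon_2=0$.
\end{proof}

\section{Spectral curves and Hamiltonian flows}\label{sec:curves}
\subsection{The complex.}
For $m\ge1$ and $0\le a<r$, take an even variable $x_{ma}$ of \emph{weight}
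$rm+a-r$ and an odd variable $y_{ma}$ of weight $rm+a-1$, both of \emph{charge}
$m$. Set $\cA=\Q[x_{ma}]$ and $\cC=\cA\otimes\Lambda[y_{ma}]$, and form the series
\[
P=\eta^r+\sum x_{ma}\zeta^m\eta^a,\qquad Y=\sum y_{ma}\zeta^m\eta^a .
\]
The \emph{spectral curve} $P=0$ is the general germ of an $r$-sheeted cover of the
$\zeta$-line whose sheets all pass through the origin. We think of $Y$ as a
Hamiltonian moving it, for the bracket
\[
\{G,H\}=\zeta\,(G_\eta H_\zeta-G_\zeta H_\eta).
\]
Since $P$ is monic in $\eta$, we can define an odd derivation $d$ of $\cC$ by
taking remainders:
\begin{equation}\label{diff}
dP\equiv\{Y,P\},\qquad dY\equiv\tfrac12\{Y,Y\}\pmod P .
\end{equation}
It preserves charge and weight, and we shall see that $d^2=0$. We write
$H^e(\cC)_{k,n}$ for the cohomology of degree $e$ in the $y_{ma}$, charge $k$ and
weight $n$. In each charge, $\cC$ is finite dimensional.

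\subsection{Smooth curves.}
Let $R=\Q[\sigma^{\pm1},t_1,t_2,\dots]$. Here $\sigma$ has charge $1$ and weight
$0$, while $t_i$ has charge $0$ and weight $i$. Put
\[
\beta(\eta)=\sum_{i\ge0}\beta_i\eta^i=\sigma\exp\sum_{i\ge1}t_i\eta^i ,
\]
and let $H|\in R[[\eta]]$ denote the restriction of $H(\zeta,\eta)$ to the curve
$\zeta=\eta^r/\beta(\eta)$. Taking for $P$ the Weierstrass polynomial of
$\eta^r-\zeta\beta(\eta)$ defines a bigraded map $\cA\to\Q[\beta_i]\subset R$, with
$x_{10}\mapsto-\sigma$. Conversely, when $x_{10}$ is invertible, the equation $P=0$
has a unique solution of the form $\zeta=\eta^r/\beta(\eta)$. Hence
\[
\cA\subset\Q[\beta_i],\qquad \cA[\sigma^{-1}]=R .
\]
For $H\in\zeta\Q[\zeta,\eta]$, define a derivation $\delta_H$ of $R$ by
\[
\delta_H\log\beta=(H|)',
\]
the prime denoting $d/d\eta$. It kills $\sigma,t_1,\dots,t_{r-2}$, and it lowers
weight. We abbreviate $\delta_{\zeta^m\eta^a}$ to $\delta_{ma}$.

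\begin{lemma}\label{flows}
a) One has $[\delta_G,\delta_H]=-\delta_{\{G,H\}}$ and
$\delta_GP\equiv\{G,P\}$ modulo $P$.

b) The $R$-module with basis $dt_i$, $i\ge r-1$, has a basis $y_{ma}$ dual to the
$\delta_{ma}$, $0\le a<r$. This makes $\cC$ a subcomplex of the de Rham complex of
$R$ in these variables.
\end{lemma}

\begin{proof}
The chain rule gives
\[
(\zeta H_\zeta)|\,(G|)'-(\zeta G_\zeta)|\,(H|)'=\{G,H\}|,\qquad
\delta_G(H|)=(\delta_GH)|-(\zeta H_\zeta)|\,(G|)',
\]
where $H$ may have coefficients in $R$. If it has constant coefficients, we obtain
\begin{equation}\label{comm}
\delta_G(H|)-\delta_H(G|)=-\{G,H\}|,
\end{equation}
whose derivative is the first formula in a). Taking $H=P$, for which $P|=0$, gives
the second.

Since $(\zeta^m\eta^a)|=\sigma^{-m}\eta^{rm+a}+\cdots$, the $\delta_{ma}$ are
obtained from the $\partial/\partial t_i$, $i\ge r-1$, by an invertible triangular
matrix. The dual basis is determined by
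$Y|=\sum_{i\ge r-1}\eta^{i+1}dt_i/(i+1)$. On functions $d=\sum y_{ma}\delta_{ma}$,
which gives the first half of Equation (\ref{diff}). The second half follows from
$d(Y|)=0$ and Equation (\ref{comm}).
\end{proof}

\section{From sheaves to spectral curves}\label{sec:strips}
\subsection{Singularities in strips.}
For a subset $\Omega\subset\C$, let $N_k(\Omega)\subset N_k$ be the subspace of
sheaves whose singularities lie in $\Omega\times\C$, and let
$N(\Omega)=\coprod_kN_k(\Omega)$. Thus $N_k(\emptyset)=M_k$, and $N_k(\Omega)$ is
open when $\Omega$ is. From now on, $\Omega_s$, for $s$ in a finite set $S$, are
open horizontal strips with disjoint closures, and $z_s$ is a point of $\Omega_s$.
We write $\Omega_S$ for the union of the strips and $F_S$ for the set of the points.

\begin{lemma}\label{shrink}
The inclusion $N_k(F_S)\subset N_k(\Omega_S)$ is a homology isomorphism. For a
single strip, so is $N_k(\Omega_s)\subset N_k$.
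\end{lemma}

\begin{proof}
Let $A\subset U_k$ be a semialgebraic set that contains the vertex and is
preserved by the dilations of ratio at most one. These dilations retract
$\pi^{-1}(A)$ onto arbitrarily small neighbourhoods, in $\pi^{-1}(A)$, of the
compact set $Q^0_k$. Hence $H^*(\pi^{-1}(A))\simeq H^*(Q^0_k)$. Placing the origin
at $z_s$, this proves the lemma for one strip. It also proves it for one strip
with the jumping points confined to a convex set $W\supset\Omega_s$ bounded by
horizontal lines.

In general, consider finite sets of horizontal lines that miss the closed strips
and separate them from each other. The sheaves with no jumping point on such a set
of lines form an open set. These open sets cover $N_k$, and the cover is closed
under finite intersections. On each of them, patching writes our inclusion as a
disjoint union of products of inclusions involving at most one strip. We conclude
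by Mayer--Vietoris.
\end{proof}

In particular, widening the strips does not change the homology. Real translations
preserve $N(\Omega_S)$. Moving the jumping points of one sheaf into the left
half-plane and those of another into the right half-plane, and then patching,
therefore defines a product on $H_*(N(\Omega_S))$.

Over $N_k(\Omega_S)$, the variety $Z$ is a disjoint union of pieces $Z_s$,
according to the strip where the modification takes place. Let $f_s,g_s$ be the
restrictions of $f,g$. Guided by Lemma \ref{hecke}, we define classes $\tau^s_i$,
for $i\ge r-1$, by
\[
f_{s*}\ell^n=(-1)^{r-1}(n+r)\,\tau^s_{n+r-1},\qquad\text{so that}\qquad
\sum_s\tau_i^s=\tau_i .
\]

These classes are local. Indeed, $f_{s*}\ell^n$ is obtained by integrating
$\ell^n$ against the Euler class of $L^{-1}\otimes K$, localised at the zeros of
$\alpha$ over $\Omega_s$. This construction commutes with pull-back to any family
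of sheaves, and it is unchanged when an isomorphism is added to $\alpha$. By
Schanuel's lemma, two such resolutions of one sheaf become isomorphic, as maps of
smooth bundles, after adding isomorphisms. So $\tau^s_i$ depends only on the family
of sheaves near its singularities over $\Omega_s$. In particular it is additive
under patching.

For $S\ne\emptyset$, let $R_S$ be the tensor product over
$\Q[\sigma^{\pm1},t_1,\dots,t_{r-2}]$ of one copy of $R$ for each $s\in S$. We mark
the objects attached to the $s$th copy with a superscript $s$. On $N_k(\Omega_S)$,
set
\[
\Theta=\sigma^k\exp\Bigl(\sum_{i=1}^{r-2}t_i\tau_i+\sum_{s\in S}\sum_{i\ge r-1}t^s_i\tau^s_i\Bigr).
\]
Evaluating $\Theta$ gives a map $\Phi_S\colon H_*(N(\Omega_S))\to R_S$, which sends
$H_{2n}(N_k(\Omega_S))$ to charge $k$ and weight $n$. Let $\cJ_S$ be its image. For
$S\subset S'$, the inclusion of spaces corresponds to the inclusion
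$R_S\subset R_{S'}$.

\begin{proposition}\label{stable}
The map $\Phi_S$ is multiplicative, and $\cJ_S$ is preserved by all the
derivations $\delta^s_H$.
\end{proposition}

\begin{proof}
The first statement is the additivity under patching. For the second, work on
$Z_s$. There $f^*\tau_i=g^*\tau_i+\ell^i$, while locality gives
$f^*\tau_i^{s'}=g^*\tau_i^{s'}$ for $s'\ne s$. Hence
$f^*\Theta=\beta^s(\ell)\,g^*\Theta$.

For a power series $\gamma$, the class $f_{s*}\gamma(\ell)$ is obtained from
$(-1)^{r-1}(\eta^r\gamma)'$ by replacing $\eta^i$ with $\tau^s_i$. Take
$\gamma=\eta^a/\beta^s$, for any $a\ge0$, so that $\eta^r\gamma=(\zeta\eta^a)|$. If
$f_s^!$ denotes the transpose of $f_{s*}$, we find
\[
\Phi_S\bigl(g_{s*}(\ell^a\cap f_s^!h)\bigr)
=\langle\Theta\cdot f_{s*}\gamma(\ell),h\rangle
=(-1)^{r-1}\delta^s_{\zeta\eta^a}\Phi_S(h).
\]
Finally, the $\zeta\eta^a$ generate the Lie algebra $\zeta\Q[\zeta,\eta]$, because
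$\{\zeta\eta^{a+1},\zeta^m\}=(a+1)m\,\zeta^{m+1}\eta^a$.
\end{proof}

\subsection{One strip.}
For one strip, $\Theta=\prod\beta(v_i)$. The next result says that the homology of
the $N_k$ is the ring of functions on spectral curves. For Hilbert schemes,
compare the formulae in \cite{Le,BN}.

\begin{proposition}\label{one}
The map $\Phi$ is a ring isomorphism from $\bigoplus_kH_*(N_k)$ onto $\cA$.
\end{proposition}

\begin{proof}
By Theorem \ref{known}, $\Phi$ is injective and its image $\cJ$ has the same
Hilbert series as $\cA$. It thus suffices to show that $\cJ\subset\cA$. We extend
scalars to $\C$.

The form of $\Theta$ gives $\cJ\subset\C[\beta_i]$. By Lemma \ref{flows}, the
locally nilpotent derivations $\delta_{\zeta^m}$ exponentiate to the translations
$P(\zeta,\eta)\mapsto P(\zeta,\eta+c(\zeta))$, with $c(0)=0$. These translations
therefore preserve $\cJ$, and they fix $\sigma$.

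Suppose that $G/\sigma^n\in\cJ$, with $G\in\cA$ and $n>0$. Then every translate of
$G$ lies in $\beta_0\C[\beta_i]$. Hence $G$ vanishes at all translates of the
Weierstrass polynomials of $\eta^r-\zeta\beta$ with $\beta_0=0$.

Now let $P$ be a general point of the hyperplane $x_{10}=0$. At $\zeta=0$, the
polynomial $\zeta^{-2}P(\zeta,\zeta c)$ in $c$ is $x_{11}c+x_{20}$, plus $c^2$ if
$r=2$, and so has a simple root. By Hensel's lemma, $P$ has a root
$\eta\in\zeta\C[[\zeta]]$. After a translation, $P=\eta P_1$, and simplicity of the
root means that $P_1(\zeta,0)$ has a simple zero. The curve $P_1=0$ is then of the
form $\zeta=\eta^{r-1}/\gamma(\eta)$, so $P$ is the Weierstrass polynomial for
$\beta=\eta\gamma$. It follows that $G$ vanishes on the whole hyperplane. Thus $G$
is divisible by $\sigma$ in $\cA$, and we conclude by induction on $n$.
\end{proof}

\subsection{Several strips.}
For $W\subset\C^2$ open, let $Q_l(W)$ be the space of length $l$ quotients of
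$\OO^r$ supported in $W$. The proof of the next lemma follows the treatment of
Hilbert schemes in \cite{dCM}.

\begin{lemma}\label{quot}
Let $W$ be convex and non-empty. Then $H_c^*(Q_l(W))$ has one basis element for
each monomial of charge $l$ in the $x_{ma}$. A monomial of weight $n$ with $b$
factors contributes in degree $2n+4b$. Inclusions of such sets $W$ induce
isomorphisms.
\end{lemma}

\begin{proof}
Let $\rho\colon Q_l(\C^2)\to\Sym^l\C^2$ be the support map, which is proper.
Represent each $x_{ma}$ by an algebraic cycle in $Q^0_m$. For a monomial $\mu$ of
weight $n$, with factors of charges $m_1,\dots,m_b$, consider the finite map
\[
\phi_\mu\colon(\C^2)^b\to\Sym^l\C^2,\qquad (p_i)\mapsto\textstyle\sum m_ip_i,
\]
and the group $\Gamma_\mu$ permuting equal factors. When the $p_i$ are distinct, we
translate the cycles to the $p_i$ and take their product. The closure of this
family is a $\Gamma_\mu$-invariant cycle of dimension $n+2b$ in the fibre product
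of $\phi_\mu$ and $\rho$. Since $(\C^2)^b$ is smooth, integration over these cycles
defines a morphism
\begin{equation}\label{decomp}
R\rho_*\Q\to\bigoplus_\mu(\phi_{\mu*}\Q)^{\Gamma_\mu}[-2n].
\end{equation}

Consider its stalk at a cycle $\xi$ with multiplicities $l_1,l_2,\dots$, so that
$\rho^{-1}(\xi)=\prod Q^0_{l_i}$. As $\mu$ varies, the $\Gamma_\mu$-orbits in
$\phi_\mu^{-1}(\xi)$ correspond bijectively to the sequences of monomials $\mu_i$
of charges $l_i$. The component of (\ref{decomp}) for such a sequence can be
computed at a nearby configuration of general points. The cycle there is the
product of the cycles obtained by patching together the factors of each $\mu_i$. So
this component is evaluation on
\[
\mu_1\otimes\mu_2\otimes\cdots\ \in\ \bigotimes H_*(N_{l_i})=H_*(\rho^{-1}(\xi)).
\]
These classes form a basis by Proposition \ref{one}. Hence (\ref{decomp}) is an
isomorphism, and we take its compactly supported cohomology over $\Sym^lW$.
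\end{proof}

\begin{proposition}\label{several}
For $S\ne\emptyset$, the map $\Phi_S$ is injective. Adding one strip multiplies the
Hilbert series of $\cJ_S$ by
\begin{equation}\label{factor}
\prod_{m\ge1}\prod_{a=0}^{r-1}\frac1{1-T^mu^{rm+a-1}} .
\end{equation}
\end{proposition}

\begin{proof}
We first show by induction that $H_*(N(\Omega_S))$ is even, that it has the stated
Hilbert series, and that multiplication by the class $\sigma$ of a point of $M_1$
is injective on it. For one strip this is Proposition \ref{one}.

Add a strip $\Omega_0$. By Poincar\'e duality, we may work with the compactly
supported cohomology of $N_k(\Omega_S\cup\Omega_0)$. Stratify this manifold by the
length $l$ of $E^{\vee\vee}/E$ over $\Omega_0$. Taking the double dual over
$\Omega_0$ identifies the $l$th stratum with the space of pairs consisting of
$E'\in N_{k-l}(\Omega_S)$ and a length $l$ quotient of $E'$ supported over
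$\Omega_0$. This is a homeomorphism, because the pairs $E\subset E'$ of colength
$l$ are proper over $N_k$.

For $E'$ in a small ball, the universal sheaf is locally free over
$\Omega_0\times\C$, and hence trivial there by Grauert's theorem. The stratum is
thus a fibre bundle over $N_{k-l}(\Omega_S)$ with fibre $Q_l(\Omega_0\times\C)$.
Its structure group is the connected group of holomorphic maps
$\Omega_0\times\C\to Gl(r,\C)$. By Lemma \ref{quot} and induction, the Leray
spectral sequences and the spectral sequence of the stratification are
concentrated in even degrees, and so degenerate. After duality, a factor $x_{ma}$
in Lemma \ref{quot} contributes the weight
\[
2rm-(rm+a-r)-2=rm+(r-1-a)-1,
\]
which gives the product (\ref{factor}).

Multiplication by $\sigma$ is induced by an open embedding: one patches sheaves
that jump in the left half-plane with bundles from a small ball in $M_1$ that jump
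in the right half-plane. This embedding respects the strata and their fibrations.
On the bases it induces multiplication by $\sigma$. On the fibres it comes from the
inclusion of a half-strip into $\Omega_0$, and so induces an isomorphism by Lemma
\ref{quot}. Multiplication by $\sigma$ is therefore injective, and the induction is
complete.

Now fix a weight $n$. The exponents $rm+a-r$ run once through the integers $\ge0$,
and the exponents $rm+a-1$ run once through the integers $\ge r-1$. So for large
$k$, the space $H_{2n}(N_k(\Omega_S))$ has the same dimension as the part of $R_S$
of charge $k$ and weight $n$. On the other hand, the ring $\cJ_S$ contains every
$\cA^s$, so $\cJ_S[\sigma^{-1}]=R_S$. Hence, in weight $n$ and for large $k$, the map
$\Phi_S$ is surjective, and so bijective. As multiplication by $\sigma$ is
injective, $\Phi_S$ is injective for all $k$.
\end{proof}

\section{Removing the singularities}\label{sec:remove}
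We now compare both $H_*(M_k)$ and $H^*(\cC)$ with a \v Cech complex built from
the rings $\cJ_S$. To make a spectral sequence degenerate, we need Hodge
structures. The strips are not algebraic, but Lemma \ref{shrink} lets us replace
$N_k(\Omega_S)$ by the constructible set $N_k(F_S)$.

\subsection{Weights.}
We use Saito's derived category of mixed Hodge modules and its six operations
\cite{Sa}.

\begin{lemma}\label{mhm}
Let $\iota\colon A\to X$ be the inclusion of a constructible subset of a complex
variety, with the classical topology, and let $\cF=R\iota_*\Q$. The unit
$\Q\to\cF$ and the product $\cF\otimes\cF\to\cF$ lift to the derived category of
mixed Hodge modules.
\end{lemma}

\begin{proof}
Partition $X$ into locally closed subvarieties $X_1,X_2,\dots$, each contained in
$A$ or disjoint from it, such that every $X_1\cup\dots\cup X_i$ is open. Suppose
the unit is lifted over $X_1\cup\dots\cup X_{i-1}$, and complete it to a triangle
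$C\to\Q\to\cF$. Let $\jmath$ be the open inclusion that adds $X_i$.

If $X_i$ misses $A$, the new $\cF$ is $R\jmath_*\cF$. If $X_i\subset A$, the unit is
an isomorphism along $X_i$, so the new $\cF$ is the cone of $\jmath_!C\to\Q$. Both
constructions lift.

The $!$-restriction of $\cF$ to each $X_i$ missing $A$ is zero. Hence, in either
category, there are no non-zero morphisms to $\cF$ from an object whose stalks
vanish on $A$. The cone of $\Q\to\cF\otimes\cF$ and its shifts are such objects. So
the unit extends uniquely to $\cF\otimes\cF$ in both categories, which lifts the
product.
\end{proof}

For $O\subset X$ Zariski open, $H^*(A\cap O)=H^*(O,\cF)$ thus has a mixed Hodge
structure. It is compatible with products, with restriction from $H^*(O)$, and with
Mayer--Vietoris spectral sequences of Zariski covers.

We apply this to $A=N_k(F_{S'})$ in $N_k$, for a finite set $S'$. Let $O_s$ be the
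Zariski open set of sheaves with no singularity over $z_s$. For $S\subset S'$ and
$O=\bigcap_{s\in S'\setminus S}O_s$, we have $A\cap O=N_k(F_S)$.

\begin{proposition}\label{pure}
For $S\ne\emptyset$, the group $H^{2n}(N_k(F_S))$ is pure of type $(n,n)$, and the
odd groups vanish.
\end{proposition}

\begin{proof}
By Lemma \ref{shrink} and the injectivity of $\Phi_S$, the cohomology ring is
generated by the $\tau_i$ and $\tau^s_i$. The $\tau_i$ are restricted from $N_k$,
and so are Hodge classes. It remains to treat the $\tau_i^s$.

Up to shift and twist, $\ell^n$ is a Hodge class in $H^*(f^{-1}O,f^!\Q)$, and so
gives one in $H^*(f^{-1}O,f^!\cF)$. By base change, $f^!\cF$ is supported in the
closure of $f^{-1}(A)$. It is therefore supported on the disjoint closed
subvarieties of $Z$ where the modification lies over one of the $z_s$. Our class
splits accordingly into a sum of Hodge classes. The trace $Rf_*f^!\cF\to\cF$ takes
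the $s$th of them to the restriction of $f_{s*}\ell^n$, as one sees by working over
the neighbourhood $N_k(\Omega_S)$ of $A\cap O$.
\end{proof}

\subsection{Starting with the bundles.}
Fix $k$, and choose strips $\Omega_0,\Omega_1,\dots,\Omega_{k+1}$, numbered from
the bottom up. For the rest of this section, $S$ runs over subsets of
$\{1,\dots,k+1\}$. Let $\check C^e=\bigoplus_{|S|=e+1}\cJ_S$, for $e\ge0$, with the
alternating sum of the inclusions as differential.

\begin{proposition}\label{cech}
a) There is an isomorphism
$H_i(M_k)\simeq\bigoplus_{2n-e=i}H^e(\check C)_{k,n}$. The summand of weight $n$ is
dual to $\gr^W_{2n}H^i(M_k)$, which is of type $(n,n)$.

b) In charges at most $k$, the following sequence is exact:
\[
0\to\cJ_{\{0\}}\to\bigoplus_{|S|=1}\cJ_{S\cup\{0\}}\to\bigoplus_{|S|=2}\cJ_{S\cup\{0\}}\to\cdots .
\]
\end{proposition}

\begin{proof}
A sheaf has at most $k$ singularities, so $O_1,\dots,O_{k+1}$ cover $N_k$. Let
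$\Q_S$ be the extension by zero of the constant sheaf on the intersection of those
of these sets whose index is not in $S$. We have the exact Mayer--Vietoris sequence
\[
0\to\Q_\emptyset\to\bigoplus_{|S|=1}\Q_S\to\bigoplus_{|S|=2}\Q_S\to\cdots .
\]
Take $A=N_k(\{z_1,\dots,z_{k+1}\})$, apply $R\mathrm{Hom}(\,\cdot\,,\cF)$, and
dualise. The first term gives $H_*(M_k)$, with its usual Hodge structure since
$\cF=\Q$ over $M_k$. We obtain a spectral sequence of mixed Hodge structures
\[
E_1=\bigoplus_{|S|=e+1}H_i(N_k(F_S))\ \Longrightarrow\ H_{i-e}(M_k).
\]
Its first page is the charge $k$ part of $\check C$. The later differentials change
$i$, and so vanish by Proposition \ref{pure}. This proves a).

For b), add $z_0$ to the set defining $A$ and keep the first term. In any charge
at most $k$, we obtain a spectral sequence converging to zero. All its terms are
now pure, so its first page is exact.
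\end{proof}

\subsection{Starting with the complex.}
The ring $\cJ_{S\cup\{0\}}$ contains $\cA^0$ and is preserved by the
$\delta^0_{ma}$. By Lemma \ref{flows}, $\cJ_{S\cup\{0\}}\otimes\Lambda[y_{ma}]$ is
therefore a subcomplex of the de Rham complex of $R_{S\cup\{0\}}$ in the variables
$t^0_i$, $i\ge r-1$. For $S=\emptyset$ it is $\cC$. Otherwise there is a Poincar\'e
lemma.

\begin{proposition}\label{poincare}
For $S\ne\emptyset$, the inclusion
$\cJ_S\subset\cJ_{S\cup\{0\}}\otimes\Lambda[y_{ma}]$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
Let $s$ be the least element of $S$. Filter $R_{S\cup\{0\}}$ by the powers of the
ideal generated by the $t^0_i-t^s_i$. The filtration is finite in each weight. By
Lemma \ref{flows}, the associated graded ring is a polynomial ring
$R_S[\xi_{ma}]$, on which $\delta^0_{ma}$ induces $\partial/\partial\xi_{ma}$. The
variable $\xi_{ma}$ has the charge and weight of $y_{ma}$.

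Setting $t^0=t^s$ corresponds to including $\Omega_0$ and $\Omega_s$ into their
convex hull, which is a strip missing the other strips of $S$. By Lemma
\ref{shrink}, this substitution maps $\cJ_{S\cup\{0\}}$ into $\cJ_S$. Thus
$\gr\cJ_{S\cup\{0\}}$ is a graded subspace of $R_S[\xi_{ma}]$ that is closed under
differentiation and whose constant terms lie in $\cJ_S$. It follows that
\[
\gr\cJ_{S\cup\{0\}}\subset\cJ_S[\xi_{ma}].
\]
By Proposition \ref{several}, both sides have the same Hilbert series, so they are
equal.

Give each $y_{ma}$ filtration degree one. The associated graded complex is then
$\cJ_S[\xi_{ma}]\otimes\Lambda[y_{ma}]$, with differential
$\sum y_{ma}\,\partial/\partial\xi_{ma}$. Its cohomology is $\cJ_S$.
\end{proof}

Now form the double complex
$\bigoplus_{S\ne\emptyset}\cJ_{S\cup\{0\}}\otimes\Lambda[y_{ma}]$, as in the usual
comparison of \v Cech and de Rham cohomology. In charge $k$, it is
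quasi-isomorphic to $\cC$ by Proposition \ref{cech} b), and to $\check C$ by
Proposition \ref{poincare}. With Proposition \ref{cech} a), this proves our main
result.

\begin{theorem}\label{main}
Let $r\ge2$ and $k\ge0$, and let $M_k$ be the moduli space of framed $SU(r)$
instantons of charge $k$. Let $\cC$ be the complex defined by Equation
(\ref{diff}). Then, for every $i$,
\[
H_i(M_k;\Q)\simeq\bigoplus_{2n-e=i}H^e(\cC)_{k,n}.
\]
The summand of weight $n$ is dual to $\gr^W_{2n}H^i(M_k;\Q)$, which is of Hodge
type $(n,n)$.
\end{theorem}

Inverting $\sigma$ turns $\cC$ into the full de Rham complex of Lemma \ref{flows}.
Its cohomology $\Q[\sigma^{\pm1},t_1,\dots,t_{r-2}]$ is the rational homology of
$\Omega^3SU(r)$, in agreement with the Atiyah--Jones conjecture. At the other
extreme, a non-zero monomial of charge $k$ contains at most $\sqrt{2rk}$ of the
$y_{ma}$. So although $M_k$ has real dimension $4rk$ and is not affine for $k\ge1$,
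its rational homology vanishes above degree $2rk+2r\sqrt{2rk}$.

\section{Betti numbers}\label{sec:betti}
\subsection{Instantons.}
From now on $r=2$. Write $P=\eta^2+x_1\eta+x_0$ and $Y=y_0+c\,\eta$, where
$x_0,x_1,y_0,c$ are series in $\zeta$. Put $q=x_0-x_1^2/4$, and let a dot denote
$\zeta\,d/d\zeta$. Equation (\ref{diff}) gives
\[
dq=c\,\dot q+2\dot c\,q,\qquad dc=c\,\dot c,\qquad dx_1=c\,\dot x_1+\dot c\,x_1-2\dot y_0 .
\]
The coefficients of $q$, $c$, $x_1$ and $dx_1$ freely generate $\cC$, and the last
two families generate a contractible tensor factor. What is left is the complex
(\ref{su2}).

Up to sign, this is the Chevalley--Eilenberg complex of the Lie algebra $\fL$
spanned by the vector fields $L_a=\zeta^{a+1}d/d\zeta$, $a\ge1$, with coefficients
in $\Q[q_m]$. The action is $L_aq_{a+b}=-(2a+b)q_b$, the $q_m$ being the coordinates
of the quadratic differential $q\,(d\zeta/\zeta)^2$. Let $H^e_{k,p}$ be the part of
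$H^e(\fL;\Q[q_m])$ of charge $k$ and of degree $p$ in the $q_m$.

\begin{theorem}\label{gf}
For $SU(2)$, one has $H_i(M_k;\Q)\simeq\bigoplus H^e_{k,p}$, the sum being over
the $e,p\ge0$ with $4(k-p)-e=i$.
\end{theorem}

The complex can be made much smaller. The next lemma is close to the results of
Feigin and Fuks on tensor fields \cite{FF}.

\begin{lemma}\label{small}
The groups $H^e_{k,p}$ are the cohomology of a complex whose $e$th term has
dimension the number of partitions of $k-p$ into $e$ distinct parts greater than
$p$.
\end{lemma}

\begin{proof}
Define $\fL$-modules by $A_0=\Q[q_m]$, $D_e=A_e[q_{e+1}^{-1}]$ and
$A_{e+1}=D_e/A_e$, so that the $D_e$ form a resolution of $A_0$. A basis of $D_e$
is given by the $q_1^{-a_1}\cdots q_e^{-a_e}\mu$, where $a_i\ge1$ and $\mu$ is a
monomial in $q_{e+1}^{\pm1},q_{e+2},\dots$. In degree $p$, such an element has
charge at least
\begin{equation}\label{charge}
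(e+1)p+\sum_i(e+1-i)\,a_i ,
\end{equation}
with equality exactly when $\mu$ is a power of $q_{e+1}$. For fixed $k$ and $p$,
the resolution is therefore finite and finite dimensional.

Filter $D_e$ by increasing $\sum a_i$, and then by decreasing $\sum ia_i$. The
quotients are copies of $\Q[q_{e+1}^{\pm1},q_{e+2},\dots]$, with $q_1,\dots,q_e$
set to zero. In the complex of this module $dq_{e+1}=0$, and the elements
\[
dq_{e+1+m}=(2m+e+1)\,q_{e+1}c_m+\cdots
\]
can replace the $c_m$ as generators. Its cohomology is thus $\Q[q_{e+1}^{\pm1}]$.

Hence each $D_e$ is acyclic, and the invariants of the $D_e$ compute $H^*_{k,p}$.
These invariants are counted by the $(a_i)$ for which (\ref{charge}) equals $k$,
that is, by the stated partitions.
\end{proof}

\begin{corollary}\label{numbers}
Let $k\ge1$, and let $b_i$ be the Betti numbers of $M_k$ for $SU(2)$.

a) For $0<i<8k/3+2$, one has $b_i=1$ if $i>2k$ and $i\equiv3$ modulo $4$, and
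$b_i=0$ otherwise.

b) One has $b_i=0$ for $i\ge4k$, and no Hodge weight exceeds $4k$. The weight $4k$
occurs exactly when $k=(3e^2\pm e)/2$ for some $e\ge1$. It then occurs once, in
degree $4k-e$.

c) For $k\le8$, the reduced rational homology has one generator in each of the
following degrees, and is otherwise zero:
\[
\begin{array}{c|cccccccc}
k&1&2&3&4&5&6&7&8\\\hline
i&3&7&7&11&11,15,18&15&15,19,26&19,23,26
\end{array}
\]
\end{corollary}

\begin{proof}
In Lemma \ref{small}, the term $e=0$ occurs only for $p=k$, and the term $e=1$
occurs, once, exactly when $k-p>k/2$. The $e$th term vanishes unless
$k-p\ge ep+e(e+1)/2$, which gives $i\ge4ek/(e+1)+e$. For $e\ge2$ this is at least
$8k/3+2$. The differential lowers $i$, so a) follows.

Part b) is the case $p=0$, together with Goncharova's theorem \cite{Go}: for
$e\ge1$, the space $H^e(\fL;\Q)$ has a basis of two classes, of charges
$(3e^2\pm e)/2$.

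For c), the case $p=0$ is settled by b). For $p\ge1$ and $k\le8$, the complex of
Lemma \ref{small} has at most one non-zero term, except when $p=1$ and $k=6,7,8$.
In these three cases its non-zero terms are $e=1,2$, of dimensions $(1,1)$, $(1,1)$
and $(1,2)$. It remains to see that $H^1_{k,1}=0$ for $k\ge6$.

A cocycle $\psi$ is determined by its values on the generators $L_1,L_2$. After
subtracting a coboundary, $\psi(L_1)=0$ and $\psi(L_2)=\lambda q_{k-2}$. The
relation $[L_1,[L_1,[L_1,L_2]]]=6[L_2,[L_1,L_2]]$ then gives
\[
\lambda\,(L_1^3-6L_2L_1+6L_3)\,q_{k-2}=0 .
\]
Each of the three terms in parentheses sends $q_{k-2}$ to a negative multiple of
$q_{k-5}$, so $\lambda=0$.
\end{proof}

The entry for $k=1$ is the homology of $SO(3)$, and the entry for $k=2$ agrees
with \cite{Ha}.

\subsection{Calorons.}
Let $\cM_{k,j}$ be the space of bundles $E\in M_k$ with a subbundle
$\OO(-j)\subset E|_{w=0}$ whose fibre at infinity is spanned by $(0,1)$. For
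$j\ge0$, this is the moduli space of Nahm data for framed $SU(2)$ calorons of
instanton charge $k$ and monopole charge $j$ \cite{CH2}. By \cite{CH1}, the Nahm
transform identifies it with the closure of the set of generic calorons.

\begin{theorem}
For $j>k$, one has $H_i(\cM_{k,j};\Q)\simeq H_i(M_k;\Q)\oplus H_{i-1}(M_k;\Q)$, the
right hand side being given by Theorem \ref{gf}.
\end{theorem}

\begin{proof}
Let $\cS_j$ be the space of pairs $(E,\phi)$, where $\phi$ is a section of
$E|_{w=0}(j)$ with value $(0,1)$ at infinity. Then $\cM_{k,j}$ is the complement of
the locus $\Delta$ where $\phi$ has a zero. We have
$E|_{w=0}\simeq\OO(a)\oplus\OO(-a)$ with $a=\dim\ker B_2\le k$. Since $j>k$, both
$\cS_j$ and $\cS_{j-1}$ are thus affine bundles over $M_k$, of ranks $2j$ and
$2j-2$.

Multiplying $\phi$ by $z-z_0$ defines a finite map
$\nu\colon\cS_{j-1}\times\C\to\Delta$. Over the stratum where there are exactly $l$
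zeros, $\nu$ is the product of $\cM_{k,j-l}$ with the addition map
$\Sym^{l-1}\C\times\C\to\Sym^l\C$. The latter is a finite map between copies of
$\C^l$, and so is an isomorphism on rational cohomology with compact supports. The
same then holds for $\nu$. Poincar\'e duality gives an exact sequence
\[
\cdots\to H^{i-2}(M_k)\to H^i(M_k)\to H^i(\cM_{k,j})\to H^{i-1}(M_k)\to\cdots .
\]
By the projection formula, the first map is multiplication by a class in
$H^2(M_k)$. This group is zero by Corollary \ref{numbers}.
\end{proof}

For $j\le k$, the space $\cS_{j-1}$ is no longer an affine bundle over $M_k$, and
we leave the Betti numbers of $\cM_{k,j}$ undetermined.

\end{document}
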